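\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,microtype,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rH}{\mathrm H}
\newcommand{\Pair}{\mathrm{Pair}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\rC}{\mathrm C}
\newcommand{\bI}{\mathbf I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
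\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title[Pairs of simplices and the Steinberg monoid]{Pairs of simplices, the Steinberg monoid, and the $K$-theory of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Beilinson--Goncharov--Schechtman--Varchenko on pairs of simplices for number fields. In every dimension, the rational scissors congruence group of pairs of simplices in projective space is isomorphic to the group of framed mixed Tate motives, so these groups compute algebraic $K$-theory. The proof uses the Koszul dual of the Steinberg monoid and a theorem of Kupers--Rudenko--Sierra. Over any infinite field, we also identify the scissors congruence group with a homology group of the Steinberg module, and we extend its coproduct from generic pairs to all admissible pairs.
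\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper applies the Koszul property of the Steinberg monoid, discovered by Miller--Nagpal--Patzt \cite{MNP}, to a scissors congruence problem. Beilinson, Goncharov, Schechtman and Varchenko conjectured that pairs of simplices in projective space, taken up to cutting and projective motion, compute the algebraic $K$-theory of a field. Our main result, Theorem~\ref{thm:main}, proves this for number fields. We deduce it from two statements that hold over every infinite field (Theorems~\ref{thm:generic} and \ref{thm:span}) and a recent theorem of Kupers--Rudenko--Sierra \cite{KRS2}.

Throughout, $F$ is an infinite field, and all chains and homology groups have rational coefficients.

\subsection{Pairs of simplices and algebraic $K$-theory}

A {\bf simplex} in $\PP^n$ is an ordered tuple $L=(L_0,\dots,L_n)$ of hyperplanes defined over $F$. It is nondegenerate if the hyperplanes have no common point. Its {\bf faces} are the nonempty intersections $L_I=\bigcap_{i\in I}L_i$ with $I\ne\emptyset$. A pair $(L;M)$ of nondegenerate simplices is {\bf admissible} if $L$ and $M$ have no common face. It is {\bf generic} if its $2n+2$ hyperplanes are in general position.

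\begin{definition}[\cite{BGSV1,BGSV2}]\label{def:A}
Put $A_0(F)=\Q$. For $n\ge1$, let $A_n(F)$ be the $\Q$-vector space generated by admissible pairs in $\PP^n$, subject to the following relations.
\begin{enumerate}
\item[(a)] $(L;M)$ is skew symmetric in the $L_i$ and in the $M_i$.
\item[(b)] $\sum_{i=0}^{n+1}(-1)^i(L_0,\dots,\widehat{L_i},\dots,L_{n+1};M)=0$, where degenerate terms are omitted and the other terms are required to be admissible. The same holds in the variable $M$.
\item[(c)] $(gL;gM)=(L;M)$ for $g\in\GL_{n+1}(F)$.
\end{enumerate}
Define $A_n^\gen(F)$ by replacing ``admissible'' with ``generic'' throughout.
\end{definition}

These are the evident relations among the Aomoto polylogarithms \cite{Ao}, which are the integrals of the logarithmic volume form with poles on $L$ over the simplex bounded by $M$. On generic pairs there is an analogue of the Dehn invariant \cite{BMS,BGSV2}. For $0<k<n$, its component in $A_{n-k}\otimes A_k$ is, up to an overall sign,
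\begin{equation}\label{eq:coproduct}
\sum_{I,J}\sgn(I,\bar I)\sgn(J,\bar J)\,(L_I\mid L_{\bar I};M_{0J})\otimes(M_J\mid L_{0I};M_{\bar J}).
\end{equation}
Here $I,J\subset\{1,\dots,n\}$ have sizes $k$ and $n-k$, and bars denote complements in $\{0,\dots,n\}$. The symbol $(L_I\mid\cdots)$ denotes the pair cut out on $L_I$ by the hyperplanes with the listed indices. There is also a product, given by Cartesian products of simplices.

\begin{conjecture}[\cite{BGSV1,BGSV2}]\label{conj}
These operations extend to a Hopf algebra structure on $\bigoplus_nA_n(F)$, and the $i$th cohomology of the cobar complex
\begin{equation}\label{eq:cobar}
A_n\to\bigoplus_{a+b=n}A_a\otimes A_b\to\cdots\to A_1^{\otimes n}\qquad(a,b>0),
\end{equation}
placed in degrees $1,\dots,n$, is $\mathrm{gr}^n_\gamma K_{2n-i}(F)\otimes\Q$.
\end{conjecture}

The case $n=2$ was treated in \cite{BGSV1}, using Suslin's work on the Bloch group. Goncharov \cite{Go1} and Zhao \cite{Zh} related $A_3$ to the trilogarithm, and Zhao defined the coproduct of non-generic pairs in low dimensions. To our knowledge, both halves of the conjecture have remained open for general $n$, even for $F=\Q$.

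For a number field $F$, let $\cH(F)=\bigoplus_n\cH_n(F)$ be the Hopf algebra of framed mixed Tate motives over $F$. Relative cohomology defines a map $r\colon A_n(F)\to\cH_n(F)$, which we recall in \S\ref{sec:realization}. Kupers--Rudenko--Sierra \cite{KRS2} proved that $\cH(F)$ is spanned by multiple polylogarithms, which bears on the surjectivity of $r$. They leave the comparison of their constructions with $A_n(F)$ to future work \cite[\S1.1.3]{KRS1}. The remaining problem is to show that every motivic relation among pairs of simplices follows from (a), (b) and (c).

\begin{theorem}\label{thm:main}
Let $F$ be a number field. Then $r\colon A_n(F)\to\cH_n(F)$ is an isomorphism for every $n$, and Conjecture~\ref{conj} holds for $F$. In particular, for $n\ge1$ the complex \eqref{eq:cobar} has cohomology $K_{2n-1}(F)\otimes\Q$ in degree $1$ and is exact elsewhere.
\end{theorem}

This gives a solution of Hilbert's third problem for pairs of simplices over number fields.

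\begin{corollary}\label{cor:hilbert}
Let $F$ be a number field and $n\ge2$. An element of $A_n(F)$ is zero if and only if its reduced coproduct vanishes and its real period vanishes at every complex embedding of $F$.
\end{corollary}

\subsection{Pairs of simplices and the Steinberg module}

Our first result over a general field shows that non-generic pairs contribute neither new elements nor new relations. Let $\St(E)$ denote the rational Steinberg module of a vector space $E$.

\begin{theorem}\label{thm:generic}
For every infinite field $F$ and every $n\ge1$, the natural map $A_n^\gen(F)\to A_n(F)$ is an isomorphism, and
\[A_n(F)\cong\rH_n\bigl(\GL_{n+1}(F);\St(F^{n+1})\bigr).\]
\end{theorem}

\begin{corollary}\label{cor:coproduct}
For every infinite field $F$ and $0<k<n$, there is a unique linear map $A_n(F)\to A_{n-k}(F)\otimes A_k(F)$ given on generic pairs by \eqref{eq:coproduct}.
\end{corollary}

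Let $t_1,\dots,t_n$ be affine coordinates, and let $y,a_1,\dots,a_n,x\in F$ be distinct. Write $\bI(y;a_1,\dots,a_n;x)$ for the pair
\[L=(\infty,\ t_1=a_1,\dots,\ t_n=a_n),\qquad M=(t_1=y,\ t_1=t_2,\dots,\ t_{n-1}=t_n,\ t_n=x).\]
Its Aomoto polylogarithm is an iterated integral on the line.

\begin{theorem}\label{thm:span}
For every infinite field $F$, the space $A_n(F)$ is spanned by Cartesian products of pairs of the form $\bI(y;a_1,\dots,a_m;x)$.
\end{theorem}

Expansions of Aomoto polylogarithms into iterated integrals are known at the level of functions and symbols; see \cite{Ao,CGR,MR}. Theorem~\ref{thm:span} produces such an expansion using only scissors moves. Its refinement, Theorem~\ref{thm:polytopes}, also realizes by scissors moves all the relations among iterated integrals found in \cite{KRS1}. This is what gives the injectivity of $r$.

The idea we take from \cite{MNP} is that the unipotent basis of the Steinberg module is a Poincar\'e--Birkhoff--Witt basis for a Koszul monoid. We use it twice. First, rewriting a simplex in the basis attached to a general flag never destroys admissibility, and this leads to Theorem~\ref{thm:generic}. Second, a logarithmic form together with a cone is an element of the Koszul dual, which is a commutative Hopf algebra. The pairs we need turn out to be the coinvariants of two coactions of this Hopf algebra, so we can find their generators with the antipode.

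\begin{remark}
We prove the $K$-theoretic half of Conjecture~\ref{conj} only for number fields. For an arbitrary field it would imply the Beilinson--Soul\'e vanishing conjecture. We make no claims about torsion.
\end{remark}

\subsection*{Outline of the paper}

In \S\ref{sec:prelim}, we review the Steinberg monoid, its Koszul dual, and the results of \cite{CRR,KRS1} that we use. In \S\ref{sec:generic}, we prove Theorem~\ref{thm:generic} and Corollary~\ref{cor:coproduct}. In \S\ref{sec:polytopes}, we study an algebra of polytopes and prove Theorem~\ref{thm:span}. In \S\ref{sec:number}, we specialize to number fields and prove Theorem~\ref{thm:main}.

\section{The Steinberg monoid and its Koszul dual}\label{sec:prelim}

This section fixes notation and collects known results.

\subsection{The Steinberg monoid}

Let $E$ be a vector space of dimension $m\ge1$. A {\bf flag} is a possibly empty chain of proper nonzero subspaces. Let $\cC_r(E)$ be the $\Q$-vector space with basis the flags having $r$ members. With the simplicial differential, $\cC_*(E)$ is a shift of the augmented chain complex of the Tits building. The Steinberg module $\St(E)$ is the space of cycles in $\cC_{m-1}(E)$, and $\St(0)=\Q$. A basis of $E$ has an apartment class
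\[[v_1,\dots,v_m]=\sum_{\pi\in S_m}\sgn(\pi)\bigl(\langle v_{\pi1}\rangle\subset\langle v_{\pi1},v_{\pi2}\rangle\subset\cdots\bigr)\in\St(E),\]
which depends only on the lines $\langle v_i\rangle$. Apartment classes satisfy the analogues of relations (a) and (b) of Definition~\ref{def:A} \cite{LS}. Concatenation defines the product $\St(W)\otimes\St(W')\to\St(W\oplus W')$ of the {\bf Steinberg monoid} \cite{MNP}.

The {\bf support} $\supp(\omega)$ of $\omega\in\St(E)$ is the finite set of subspaces that belong to a flag occurring in $\omega$. For a proper nonzero subspace $W$, keeping only the flags through $W$ defines a map
\[\Delta_W\colon\St(E)\to\St(W)\otimes\St(E/W).\]
We have $\Delta_W\omega=0$ if and only if $W\notin\supp(\omega)$.

Subspaces $Y$ and $Y'$ are {\bf transversal} if $Y\cap Y'=0$ or $Y+Y'=E$. Flags are transversal if all their members are. For transversal complete flags $\sigma$ and $\varphi$, let $[\sigma,\varphi]$ be the apartment class of the lines $\sigma_i\cap\varphi_{m+1-i}$, $1\le i\le m$, where $\sigma_m=\varphi_m=E$. It contains $\sigma$ with coefficient $1$, and it contains no other flag transversal to $\varphi$.

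\begin{theorem}[Solomon--Tits; see {\cite[\S IV.5]{Br}}]\label{thm:ST}
The complex $\cC_*(E)$ has homology only in degree $m-1$. For each complete flag $\varphi$, the classes $[\sigma,\varphi]$ form a basis of $\St(E)$. Equivalently, the apartment classes of the decompositions of $E$ into lines that split $\varphi$ form a basis.
\end{theorem}

This is the Poincar\'e--Birkhoff--Witt basis of \cite[\S3]{MNP}. It has two consequences. If $\omega=\sum c_\sigma\sigma$ and all the flags $\sigma$ that occur are transversal to $\varphi$, then
\begin{equation}\label{eq:straighten}
\omega=\sum c_\sigma[\sigma,\varphi].
\end{equation}
Taking $\varphi$ to pass through a subspace $W$, we see that multiplication is an isomorphism
\begin{equation}\label{eq:reeder}
\bigoplus_{W\oplus W'=E}\St(W)\otimes\St(W')\xrightarrow{\ \sim\ }\St(E),
\end{equation}
where the sum is over the complements $W'$ of $W$. On each summand, $\Delta_W$ is induced by $W'\cong E/W$.

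\subsection{The Koszul dual}

For families of rational vector spaces indexed by finite-dimensional $F$-vector spaces, or by the subspaces of a fixed one, we use the symmetric monoidal structure
\[(X\otimes Y)(V)=\bigoplus_{W\oplus W'=V}X(W)\otimes Y(W').\]
Algebras, Hopf algebras and comodules of such families are meant in this sense. An element is {\bf decomposable} if it is a sum of products of elements attached to nonzero spaces.

Let $\dim V=n\ge1$. By \eqref{eq:reeder}, the map
\[[\omega_1|\cdots|\omega_s]\longmapsto\omega_1\cdots\omega_s\otimes(W_1\subset W_1\oplus W_2\subset\cdots),\qquad\omega_i\in\St(W_i),\]
identifies the bar complex of the Steinberg monoid at $V$ with a shift of $\St(V)\otimes\cC_*(V)$. This gives the following theorem. The first statement is due to \cite{MNP} and the second to \cite{MPW}; see also \cite{CRR}.

\begin{theorem}\label{thm:koszul}
The space $\Tor^{\St}_s(\Q,\Q)(V)$ vanishes for $s\ne n$. For $s=n$ it is $\St^2(V):=\St(V)\otimes\St(V)$.
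\end{theorem}

The top term of the bar complex has a basis of {\bf words} $w=[v_1|\cdots|v_n]$. The letters of a word are lines forming a decomposition of $V$, and $w$ corresponds to
\begin{equation}\label{eq:word}
[v_1,\dots,v_n]\otimes\bigl(\langle v_1\rangle\subset\langle v_1,v_2\rangle\subset\cdots\bigr).
\end{equation}
Words form a commutative Hopf algebra under shuffle and deconcatenation, with antipode $S[v_1|\cdots|v_n]=(-1)^n[v_n|\cdots|v_1]$. The subspace $\St^2(V)$ is the common kernel of the maps that multiply two adjacent letters. It is therefore stable under deconcatenation and $S$. By \eqref{eq:word}, the shuffle product restricts to the factorwise product on $\St\otimes\St$. Thus $\St^2$ is a commutative Hopf algebra. Let $\St^\infty(V)$ be its quotient by the decomposable elements.

\subsection{Correlators}

For an affine basis $u_0,\dots,u_n$ of $V$, the {\bf Steinberg correlator} $\rC[u_0:\cdots:u_n]\in\St^\infty(V)$ is the class of
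\[[u_n-u_0,\dots,u_1-u_0]\otimes[u_n-u_0,\ u_{n-1}-u_n,\dots,\ u_1-u_2].\]
For a pair of indices $e=(i,j)$, we write $u_e=u_i-u_j$.

\begin{theorem}[\cite{CRR,KRS1}]\label{thm:correlators}
Steinberg correlators span $\St^\infty(V)$. They are invariant under translation and under cyclic rotation of the $u_i$, and their sum over the $(k,n-k)$-shuffles of $u_1,\dots,u_n$ vanishes for $0<k<n$. There is a finite set $T(n)$ of sequences $\iota=(e_1,\dots,e_n)$ of pairs of indices, with signs $\sgn(\iota)$, such that for every nonzero $h\in V^*$,
\begin{equation}\label{eq:decomp}
\rC[u_0:\cdots:u_n]=\sum_{\iota\in T(n)}\sgn(\iota)\,\rC\Bigl[0:\frac{u_{e_1}}{h(u_{e_1})}:\cdots:\frac{u_{e_n}}{h(u_{e_n})}\Bigr].
\end{equation}
Terms with a vanishing denominator are omitted.
\end{theorem}

Kupers--Rudenko--Sierra define the {\bf Goncharov Lie coalgebra} $\bigoplus_n\cG_n(F)$ using the homology of general linear groups. We need only the following description of it.

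\begin{theorem}[{\cite[Theorem C.a]{KRS1}}]\label{thm:presentation}
The $\Q$-vector space $\cG_n(F)$ is generated by symbols $\Cor(x_0,\dots,x_n)$, with $x_i\in F$ not all equal. The relations are translation invariance, cyclic invariance, the shuffle relations in $x_1,\dots,x_n$, and
\[\Cor(x_0,\dots,x_n)-\Cor(y_0,\dots,y_n)=\sum_{\iota\in T(n)}\sgn(\iota)\,\Cor\Bigl(0,\frac{x_{e_1}}{y_{e_1}},\dots,\frac{x_{e_n}}{y_{e_n}}\Bigr),\]
again omitting terms with a vanishing denominator. The symbols with distinct entries span $\cG_n(F)$.
\end{theorem}

Put $I^\cG(y;a_1,\dots,a_n;x)=\Cor(x,a_1,\dots,a_n)-\Cor(y,a_1,\dots,a_n)$.

\begin{lemma}\label{lem:Ispan}
The elements $I^\cG(y;a_1,\dots,a_n;x)$ with distinct entries span $\cG_n(F)$.
\end{lemma}

\begin{proof}
For $n=1$, the last relation of Theorem~\ref{thm:presentation} gives $I^\cG(y;0;x)=\Cor(0,x/y)$ and $\Cor(0,1)=0$, and the claim follows. Let $n\ge2$. Any two tuples of distinct elements are connected by changing one entry at a time. By cyclic invariance, all symbols with distinct entries therefore have the same image in the quotient by the elements $I^\cG$. A shuffle relation shows that a positive multiple of this image is zero.
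\end{proof}

\section{Pairs of simplices and the homology of the Steinberg module}\label{sec:generic}

Here we prove Theorem~\ref{thm:generic}. Let $E$ be the $(n+1)$-dimensional space of linear forms on $\PP^n$. We regard a simplex $L$ as a tuple of lines in $E$. Its faces are then the members of $\supp[L]$.

We treat admissible and generic pairs together. Let $\flat$ be one of the labels $\adm$ and $\gen$. Two proper nonzero subspaces of $E$ are called {\bf compatible} if they are distinct (when $\flat=\adm$) or transversal (when $\flat=\gen$). A pair $(L;M)$ is admissible, respectively generic, exactly when every face of $L$ is compatible with every face of $M$. Let
\[\Pair^\flat(E)\subset\St(E)\otimes\St(E)\]
consist of the elements $\sum c_{\sigma\tau}\,\sigma\otimes\tau$ such that, whenever $c_{\sigma\tau}\ne0$, every member of $\sigma$ is compatible with every member of $\tau$.

\subsection{General flags}

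For a flag $\zeta$ and a complete flag $\varphi$, let $\Sigma(\zeta,\varphi)$ be the poset of proper nonzero subspaces obtained from their members by sums and intersections. Two flags have a common basis, so this is the proper part of a finite distributive lattice of rank $n+1$. It is therefore shellable \cite{Bj}, and the subcomplex of $\cC_*(E)$ that it spans has homology only in degree $n$. If $\sigma$ is complete and transversal to $\varphi$, then $\Sigma(\sigma,\varphi)=\supp[\sigma,\varphi]$.

\begin{lemma}\label{lem:general}
Suppose that $Y$ is compatible with every member of $\zeta$. Then $Y$ is compatible with every member of $\Sigma(\zeta,\varphi)$ for all $\varphi$ in a dense Zariski open subset of the flag variety.
\end{lemma}

\begin{proof}
We may work over an algebraic closure. Let $P$ be the stabilizer of $\zeta$, which is a connected group. The complete flags transversal to $\zeta$ form a dense open orbit $P\varphi_0$, and $\Sigma(\zeta,g\varphi_0)=g\Sigma(\zeta,\varphi_0)$ for $g\in P$. Compatibility is an open condition. So it suffices to find, for each $Y'\in\Sigma(\zeta,\varphi_0)$, one $g\in P$ such that $gY'$ is compatible with $Y$.

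Let $\flat=\adm$. If there is no such $g$, then $Y$ is $P$-invariant. Hence $Y$ is a member of $\zeta$, contrary to the hypothesis.

Let $\flat=\gen$. Choose a basis adapted to both $\zeta$ and $Y$. Order it compatibly with $\zeta$, listing the vectors outside $Y$ first within each step. By transversality, all vectors outside $Y$ then precede all vectors in $Y$. So the resulting complete flag $\sigma$ refines $\zeta$ and is transversal to $Y$. Its stabilizer lies in $P$, and fixes only the point $\sigma_k$ in the Grassmannian of subspaces of dimension $k=\dim Y'$. By the Borel fixed point theorem, $\sigma_k$ lies in the closure of $PY'$. Thus some $gY'$ is transversal to $Y$.
\end{proof}

Since $F$ is infinite, finitely many such conditions can be met by a single flag $\varphi$ defined over $F$. We call $\varphi$ {\bf general} if it meets the conditions at hand and is transversal to the finitely many flags at hand.

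\begin{proposition}\label{prop:presentation}
Let $\widetilde A^\flat(E)$ be defined by the generators of Definition~\ref{def:A} (admissible or generic, according to $\flat$) and the relations {\rm(a)} and {\rm(b)} only. Then $(L;M)\mapsto[L]\otimes[M]$ is an isomorphism $\widetilde A^\flat(E)\to\Pair^\flat(E)$.
\end{proposition}

\begin{proof}
Let $z=\sum c_{\sigma\tau}\,\sigma\otimes\tau\in\Pair^\flat(E)$. Choose a general flag $\varphi$ and then a general flag $\psi$. By \eqref{eq:straighten},
\[z=\sum c_{\sigma\tau}[\sigma,\varphi]\otimes[\tau,\psi].\]
By two applications of Lemma~\ref{lem:general}, every pair in this sum is a generator of $\widetilde A^\flat(E)$. So the map is surjective.

For injectivity, we show that \eqref{eq:straighten} can be carried out inside $\widetilde A^\flat(E)$. Let $(L;M)$ be a generator and let $\varphi$ be general. If $Y$ is $E$ or a face of $L$, put $b_Y=Y\cap\varphi_{n+2-\dim Y}$, which is a line. Consider a chain $Y_k\subset\dots\subset Y_{n+1}=E$ of such subspaces with $\dim Y_j=j$. It gives a nondegenerate simplex, consisting of the $k$ lines $L_i\subset Y_k$ and the lines $b_{Y_{k+1}},\dots,b_{Y_{n+1}}$. For $k=n+1$ this simplex is $L$. For $k=1$ these simplices are the apartments $[\sigma,\varphi]$, where $\sigma$ runs over the complete flags of faces of $L$.

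For $k>1$, adjoin the line $b_{Y_k}$ and apply relation (b). The terms omitting some $b_{Y_j}$ with $j>k$ are degenerate. So the relation expresses the simplex in terms of simplices of the same form with $k-1$ in place of $k$. Each face of each of these simplices lies in $\Sigma(\sigma,\varphi)$ for some complete flag $\sigma$ of faces of $L$. By Lemma~\ref{lem:general}, it is compatible with the faces of $M$, so all the relations used are allowed. We obtain
\[(L;M)=\sum_\sigma c_\sigma([\sigma,\varphi];M).\]
The same identity holds in $\St(E)$, so $c_\sigma$ is the coefficient of $\sigma$ in $[L]$.

Now take any finite combination of generators. Expand all its terms using one general $\varphi$ in the first variable, and then one general $\psi$ in the second. The result is $\sum c_{\sigma\tau}([\sigma,\varphi];[\tau,\psi])$, where $\sum c_{\sigma\tau}\,\sigma\otimes\tau$ is the image of the combination in $\Pair^\flat(E)$. This proves injectivity.
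\end{proof}

\begin{remark}
Some authors also impose additivity with respect to the vertices of a simplex. Those relations hold in $\St(E)\otimes\St(E)$, so by Proposition~\ref{prop:presentation} they do not change $A_n(F)$.
\end{remark}

\begin{lemma}\label{lem:fill}
Let $N$ be a $\Q$-vector space and let $c=\sum\omega_\zeta\otimes\zeta\in N\otimes\cC_r(E)$ be a cycle with $r<n$. For each complete flag $\varphi$, there are chains $h(\zeta)$ made of flags in $\Sigma(\zeta,\varphi)$ such that $c=\partial\sum\omega_\zeta\otimes h(\zeta)$.
\end{lemma}

\begin{proof}
By induction on the number of members of $\zeta$, choose $h(\zeta)$ in $\Sigma(\zeta,\varphi)$ with $\partial h(\zeta)=\zeta-h(\partial\zeta)$. This is possible when $\zeta$ has fewer than $n$ members, because the right side is a cycle of $\Sigma(\zeta,\varphi)$ of degree less than $n$. The claim follows from $\partial c=0$.
\end{proof}

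\subsection{A vanishing result}

For a flag $\zeta$, let $\St^\flat_\zeta(E)\subset\St(E)$ consist of those $\omega$ such that every member of $\supp(\omega)$ is compatible with every member of $\zeta$. We use the following standard observation; compare \cite[\S1]{NS}.

\begin{lemma}\label{lem:center}
Let $\Gamma=U\rtimes\Gamma'$, where $U$ is an $F$-vector space. Suppose that a central subgroup $F^\times\subset\Gamma'$ acts on $U$ by scalar multiplication. Then $\rH_*(\Gamma')\to\rH_*(\Gamma)$ is an isomorphism.
\end{lemma}

\begin{proof}
In positive characteristic, $U$ is a torsion group and is rationally acyclic. In characteristic zero, the central element $2$ acts on $\rH_q(U)=\bigwedge^q_\Q U$ by $2^q$. In both cases $\rH_*(\Gamma';\rH_q(U))=0$ for $q>0$.
\end{proof}

\begin{proposition}\label{prop:vanish}
Let $\zeta$ be a nonempty flag with stabilizer $P\subset\GL(E)$. Then $\rH_*(P;\St^\flat_\zeta(E))=0$.
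\end{proposition}

\begin{proof}
{\bf Case 1: $\flat=\adm$.} Let $W$ be the largest member of $\zeta$. Let $N\cong\Hom(E/W,W)\rtimes F^\times$ be the group of automorphisms acting by a scalar on $W$ and trivially on $E/W$. It is normal in $P$, so it suffices to show that the homology of $N$ vanishes. More generally, let $Y\subsetneq W$ be any subspace, and let $\eta$ be a flag in $E/Y$ with largest member $W/Y$. We show that $\rH_*(N;\St^\adm_\eta(E/Y))=0$ by induction on the length of $\eta$.

Suppose that the length is one. Then the module is the kernel of the surjection $\Delta_{W/Y}$, whose target is a trivial $N$-module. The group $N$ permutes the complements of $W/Y$ transitively, with stabilizer $N'\cong\Hom(E/W,Y)\rtimes F^\times$. By \eqref{eq:reeder} and Shapiro's lemma, the map induced by $\Delta_{W/Y}$ on homology is $\rH_*(N')\to\rH_*(N)$ tensored with that trivial module. This is an isomorphism, since both groups have the homology of $F^\times$ by Lemma~\ref{lem:center}.

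For a longer flag, let $Y'/Y$ be the smallest member and let $\eta'$ be the rest of $\eta$. The map $\Delta_{Y'/Y}$ gives an exact sequence
\[0\to\St^\adm_\eta(E/Y)\to\St^\adm_{\eta'}(E/Y)\to\St(Y'/Y)\otimes\St^\adm_{\eta'/Y'}(E/Y')\to0.\]
For surjectivity, lift $a\otimes b$ to the product of $a$ with a copy of $b$ in a complement of $Y'/Y$. The group $N$ acts trivially on $\St(Y'/Y)$. So the last two terms have no homology by induction, and neither does the first.

{\bf Case 2: $\flat=\gen$.} Let $\cC'_*\subset\cC_*(E)$ be spanned by the flags transversal to $\zeta$. By Lemmas~\ref{lem:general} and \ref{lem:fill}, its only homology is $\St^\gen_\zeta(E)$, in degree $n$. (This complex was studied by Abramenko \cite{Ab}.) We must show that $\cC'_*$ has no $P$-hyperhomology.

Fix a complete flag $\tau$ transversal to $\zeta$. For $J\subset\{1,\dots,n\}$, the group $P$ is transitive on the flags in $\cC'_*$ whose set of dimensions is $J$. Let $P_J\subset P$ be the stabilizer of the $\tau_i$ with $i\in J$. The hyperhomology spectral sequence has
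\[E^1_{r,*}=\bigoplus_{|J|=r}\rH_*(P_J),\]
and $d^1$ is the alternating sum of the maps induced by inclusions.

Choose a member $Z$ of $\zeta$ and let $j$ be its codimension, so that $E=Z\oplus\tau_j$. Let $j\notin J$. An element $g\in P_J$ preserves $\tau_i\cap Z$ for $i\in J$ with $i>j$, and it preserves the image of $\tau_i$ in $E/Z$ for $i\in J$ with $i<j$. Hence the block diagonal part of $g$ with respect to $Z\oplus\tau_j$ lies in $P_{J\cup\{j\}}$. It follows that $P_J=U\rtimes P_{J\cup\{j\}}$ for a linear subspace $U\subset\Hom(E/Z,Z)$. The scalars on $Z$ are central in $P_{J\cup\{j\}}$. By Lemma~\ref{lem:center}, $\rH_*(P_{J\cup\{j\}})\to\rH_*(P_J)$ is an isomorphism. So $E^1$ is the mapping cone of an isomorphism, and $E^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Consider the subcomplex
\[X^\flat_*=\bigoplus_\zeta\St^\flat_\zeta(E)\otimes\zeta\ \subset\ \St(E)\otimes\cC_*(E).\]
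Its cycles in the top degree $n$ are $\Pair^\flat(E)$. Let $\sum\omega_\zeta\otimes\zeta$ be a cycle of lower degree, and fill it as in Lemma~\ref{lem:fill} with $\varphi$ general. By Lemma~\ref{lem:general}, applied to the members of $\supp(\omega_\zeta)$, the filling lies in $X^\flat_*$. So $X^\flat_*$ has homology only in degree $n$. Its $n$th hyperhomology for $\GL(E)$ is therefore $\Pair^\flat(E)_{\GL(E)}$. By Proposition~\ref{prop:presentation}, this is $A_n(F)$ or $A_n^\gen(F)$, according to $\flat$.

By Proposition~\ref{prop:vanish} and Shapiro's lemma, $\rH_*(\GL(E);X^\flat_r)=0$ for $r\ge1$. So the inclusion of $X^\flat_0=\St(E)$ induces an isomorphism
\[\rH_n(\GL(E);\St(E))\cong\Pair^\flat(E)_{\GL(E)}.\]
These isomorphisms commute with the inclusion $X^\gen_*\subset X^\adm_*$.
\end{proof}

\subsection{The coproduct}

By Theorem~\ref{thm:generic}, Corollary~\ref{cor:coproduct} amounts to saying that \eqref{eq:coproduct} respects the relations of $A^\gen_n(F)$. Such a check goes back to \cite{BGSV2}. We include one because our relations allow degenerate terms.

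\begin{proof}[Proof of Corollary~\ref{cor:coproduct}]
For a nonempty finite set $\cL$ of lines in $E$, let $O^k(\cL)\subset\bigoplus_{\dim Y=k}\St(Y)$ be spanned by the apartment classes of independent $k$-tuples from $\cL$. This is the Orlik--Solomon algebra of $\cL$. The alternating sum $\partial$ of deletions makes it an exact complex. Put $\bar O^k=\ker(\partial|_{O^k})=\partial O^{k+1}$.

Let $\cM$ be a second such set, and suppose that every span of lines of $\cL$ is transversal to every span of lines of $\cM$. For $\omega\in O^{n+1}(\cL)$ and $c\in O^{n-k+1}(\cM)$, pair the second factor of each $\Delta_Y\omega$, for $\dim Y=k$, with the image of $c$ in $\St(E/Y)$. By Proposition~\ref{prop:presentation}, this defines $\alpha_\omega(c)\in O^k(\cL)\otimes A_{n-k}$, linear in $\omega$ and in $c$. On apartment classes,
\[\alpha_{[L]}[M_i:i\in J]=\sum_{|I|=k}\sgn(I,\bar I)\,[L_i:i\in I]\otimes(L_I\mid L_{\bar I};M_J).\]
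By relation (b), $\alpha_\omega(c)$ depends only on $\partial c$.

We claim that $(\partial\otimes1)\alpha_\omega(c)=0$. Fix $I'$ of size $k-1$. The coefficient of $[L_i:i\in I']$ is an alternating sum over $i\notin I'$ of pairs in the spaces $E'/L_i$, where $E'=E/\langle L_l:l\in I'\rangle$. Identify each of these spaces with the hyperplane $Y'\subset E'$ spanned by the $M_j$ with $j\in J$. The pairs then have the same second simplex. Their first simplices add up to the image of the cycle $[L_i:i\notin I']\in\St(E')$ under the map $\sigma\mapsto\sigma\cap Y'$ on complete flags. This image is zero, because $\sigma\cap Y'$ does not depend on the line $\sigma_1$. The claim follows from Proposition~\ref{prop:presentation}.

We thus have a map $\alpha_\omega\colon\bar O^{n-k}(\cM)\to\bar O^k(\cL)\otimes A_{n-k}$. Symmetrically, each $\mu\in O^{n+1}(\cM)$ gives a map $\beta_\mu\colon\bar O^k(\cL)\to\bar O^{n-k}(\cM)\otimes A_k$. The trace of $\beta_\mu\alpha_\omega$ is an element of $A_{n-k}\otimes A_k$. It is bilinear in $(\omega,\mu)$, projectively invariant, and unchanged when $\cL$ or $\cM$ is enlarged. For a generic pair, computing it in the bases $\partial[L_0,L_i:i\in I]$ and $\partial[M_0,M_j:j\in J]$ gives \eqref{eq:coproduct}. To check relation (b), take $\cL$ to consist of all $n+2$ lines in the relation and use linearity in $\omega$. The variable $M$ is treated in the same way.
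\end{proof}

\section{Polytopes and iterated integrals}\label{sec:polytopes}

Let $\dim V=n$, and let $E=F\cdot1\oplus V$ be the space of affine functions on $V^*$. The line $\langle1\rangle\subset E$ is the hyperplane at infinity, and the hyperplane $V\subset E$ is the origin of $V^*$. We embed $\St(V)$ in $\St(E)$ by $\omega\mapsto[1]\omega$. Define
\begin{align*}
P(V)&=\St(V)\otimes\{\mu\in\St(E):\text{no member of }\supp(\mu)\text{ contains }1\},\\
P^\circ(V)&=\St(V)\otimes\{\mu\in\St(E):\text{no member of }\supp(\mu)\text{ contains $1$ or lies in }V\}.
\end{align*}
An element of $P(V)$ should be pictured as a logarithmic form together with a bounded polytope. It lies in $P^\circ(V)$ if no facet of the polytope passes through the origin.

Every member of $\supp([1]\omega)$ contains $1$ or lies in $V$, so $P^\circ(V)\subset\Pair^\adm(E)$. Hence there is a map
\begin{equation}\label{eq:PtoA}
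\mathsf P_n:=P^\circ(F^n)_{\GL_n(F)}\longrightarrow A_n(F).
\end{equation}
Any generic pair lies in $P^\circ(V)$ after a projective transformation taking $L_0$ to $\langle1\rangle$ and $\langle L_1,\dots,L_n\rangle$ to $V$. So \eqref{eq:PtoA} is surjective by Theorem~\ref{thm:generic}.

We regard $\bI(y;a_1,\dots,a_n;x)$ as an element of $P^\circ(V)$, where $V$ has basis $v_i=a_i-t_i$. The goal of this section is the following refinement of Theorem~\ref{thm:span}.

\begin{theorem}\label{thm:polytopes}
The Cartesian product makes $\mathsf P=\bigoplus_n\mathsf P_n$ a commutative graded algebra. For each $n\ge1$, there is a linear surjection from $\cG_n(F)$ onto the indecomposables of $\mathsf P_n$. It sends $I^\cG(y;a_1,\dots,a_n;x)$, with distinct entries, to the class of $\bI(y;a_1,\dots,a_n;x)$.
\end{theorem}

\subsection{Two coactions of the Koszul dual}

A subspace of $E$ not containing $1$ has the form $\{v-q(v):v\in W\}$ for a unique subspace $W\subset V$ and functional $q\in W^*$. So a complete flag of such subspaces is the same as a point $q\in V^*$ together with a complete flag of $V$. By \eqref{eq:word}, we may write each $z\in P(V)$ uniquely as $\sum_q(q,s_q)$, where $s_q$ is a combination of words. Geometrically, $s_q$ records the form and the tangent cone of the polytope at the vertex $q$.

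Put $D(V)=\Q[V^*]\otimes\St^2(V)$. This is a commutative algebra with product $(q,s)(q',s')=(q\oplus q',ss')$. For a word $w$, let $w_{\le k}$ and $w_{>k}$ be the subwords formed by the first $k$ and the last $n-k$ letters. Let $q_{\le k}$ and $q_{>k}$ be the restrictions of $q$ to their spans. Define
\begin{align*}
\rho(q,w)&=\sum_{0\le k\le n}(q_{\le k},w_{\le k})\otimes w_{>k},&
\lambda(q,w)&=\sum_{k\,:\,q_{\le k}=0}w_{\le k}\otimes(q_{>k},w_{>k}).
\end{align*}
These formulas define a right coaction $\rho\colon D\to D\otimes\St^2$ and a left coaction $\lambda\colon D\to\St^2\otimes D$. Both are algebra maps, since a cut of a shuffle of two words is a pair of shuffles of cuts of those words. They commute, since both composites are the sum over the pairs of cuts $k\le l$ with $q_{\le k}=0$.

\begin{lemma}\label{lem:coinvariants}
We have
\[P(V)=\{z\in D(V):\rho z=z\otimes1\},\qquad P^\circ(V)=\{z\in P(V):\lambda z=1\otimes z\}.\]
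\end{lemma}

\begin{proof}
A chain $\sum(q,s_q)$ is a cycle if and only if it is killed by each of the $n$ maps that omit one member of a complete flag of $E$. Omitting one of the first $n-1$ members retains $q$. These conditions say that every $s_q$ lies in $\St^2(V)$.

Omitting the last member retains the flag of $V$ and the functional $q_{\le n-1}$. By Theorem~\ref{thm:ST}, the words with a given flag have linearly independent apartment classes. So this condition says that the term $k=n-1$ of $\rho z$ vanishes. The terms with $k<n-1$ are obtained from that term by further deconcatenation and restriction, so they vanish as well. This proves the first equality.

The flag of $(q,[v_1|\cdots|v_n])$ has a member in $V$ if and only if $q(v_1)=0$. If no such term occurs in $z$, then $\lambda z=1\otimes z$. Conversely, the term $k=1$ of $\lambda$ sends distinct pairs $(q,w)$ with $q(v_1)=0$ to linearly independent elements. This proves the second equality.
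\end{proof}

Thus $P^\circ\subset P\subset D$ are subalgebras, and $\lambda$ restricts to a coaction on $P$. The product is the Cartesian product of forms and polytopes, because the tangent cone of a product at a vertex is the product of the tangent cones.

\subsection{Indecomposables}

The indecomposables of $D(V)$ are $\Q[V^*]\otimes\St^\infty(V)$. Let $J(V)\subset\Q[V^*]$ be spanned by the differences $[q]-[q']$ with $q$ and $q'$ nonzero.

\begin{proposition}\label{prop:indecomposables}
For $V\ne0$, the map $\sum(q,s_q)\mapsto\sum[q]\otimes s_q$ induces a $\GL(V)$-equivariant isomorphism from the indecomposables of $P^\circ(V)$ to $J(V)\otimes\St^\infty(V)$.
\end{proposition}

\begin{proof}
For $z\in P^\circ(V)$, Lemma~\ref{lem:coinvariants} gives $s_0=0$ and $\sum_qs_q=0$. So the image lies in $J(V)\otimes\St^\infty(V)$.

We now construct an algebra retraction onto $P^\circ$. It is the usual projection onto the coinvariants of a Hopf module \cite[\S4.1]{Sw}, applied twice. We work with families indexed by the subspaces of $V$. For $\xi\in V^*$, define $j_\xi\colon\St^2\to D$ by $j_\xi(s)=(\xi|_W,s)$ for $s\in\St^2(W)$. This is a map of algebras and of right comodules. In Sweedler notation, put
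\[R_1(z)=\sum z_{(0)}\,j_0(Sz_{(1)}),\qquad\text{where }\rho z=\sum z_{(0)}\otimes z_{(1)}.\]
This is an algebra map because $D$ is commutative. It is the identity on $P$, and the antipode identity gives $\rho R_1(z)=R_1(z)\otimes1$. So $R_1$ is an algebra retraction $D\to P$.

Fix $\xi\ne0$. A subscript $\xi$ will denote the elements involving only words with no letter in $\ker\xi$. These elements are preserved by all the structure maps. For $s\in\St^2_\xi$, put
\[\kappa(s)=\sum j_0(s_{(1)})\,j_\xi(Ss_{(2)}).\]
Then $\kappa$ is an algebra map. It takes values in $P_\xi$, since
\[\rho\kappa(s)=\sum j_0(s_{(1)})j_\xi(Ss_{(4)})\otimes s_{(2)}Ss_{(3)}=\kappa(s)\otimes1.\]
It is a map of left comodules, because $j_0$ is one and $\lambda j_\xi(s)=1\otimes j_\xi(s)$ on $\St^2_\xi$. As before,
\[R_2(z)=\sum\kappa(Sz_{(-1)})\,z_{(0)},\qquad\text{where }\lambda z=\sum z_{(-1)}\otimes z_{(0)},\]
is an algebra retraction $P_\xi\to P^\circ_\xi$. Put $R=R_2R_1\colon D_\xi\to P^\circ_\xi$.

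To prove injectivity, suppose that $z\in P^\circ(V)$ is a sum of products $\sum z_iz_i'$ in $D$. Since $F$ is infinite, there is a $\xi$ that is nonzero on every letter involved. Then $z=R(z)=\sum R(z_i)R(z'_i)$ is decomposable in $P^\circ$.

To prove surjectivity, let $s\in\St^2(V)$, and choose $\xi$ nonzero on its letters. Modulo decomposables of $D$, we have $Ss\equiv-s$. Hence, for $q\ne0$,
\[R_1(q,s)\equiv(q,s)-(0,s),\qquad\kappa(s)\equiv(0,s)-(\xi,s).\]
For $z=\sum(q,s_q)\in P_\xi(V)$, only the terms $k=0$ and $k=n$ of $\lambda z$ contribute to $R_2(z)$ modulo decomposables. This gives $R_2(z)\equiv z-\kappa(s_0)$. Therefore $R(q,s)\equiv(q,s)-(\xi,s)$. Differences of these elements span $J(V)\otimes\St^\infty(V)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:polytopes} and \ref{thm:span}}

\begin{proof}[Proof of Theorem~\ref{thm:polytopes}]
Taking coinvariants turns $P^\circ$ into a commutative graded algebra $\mathsf P$. Coinvariants are right exact. So by Proposition~\ref{prop:indecomposables}, the indecomposables of $\mathsf P_n$ are
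\[Q_n=\bigl(J(V)\otimes\St^\infty(V)\bigr)_{\GL(V)}.\]

Fix an affine basis $u_0,\dots,u_n$ of $V$. For a nonconstant tuple $x=(x_0,\dots,x_n)$, let $h_x\in V^*$ be the nonzero functional with $h_x(u_i-u_0)=x_i-x_0$. Put $h_*=h_{(0,1,\dots,1)}$, and define
\[c(x)=([h_x]-[h_*])\otimes\rC[u_0:\cdots:u_n]\in Q_n.\]
This does not depend on the affine basis. We check the relations of Theorem~\ref{thm:presentation} using Theorem~\ref{thm:correlators}.

Translation invariance is clear. The shuffle relations hold because $h_*$ is unchanged when $u_1,\dots,u_n$ are permuted. Next, we have
\begin{equation}\label{eq:difference}
c(x)-c(y)=([h_x]-[h_y])\otimes\rC[u_0:\cdots:u_n].
\end{equation}
Expand the right side by \eqref{eq:decomp} with $h=h_y$. On the vector $u_e/y_e$, the functional $h_y$ takes the value $1$ and $h_x$ takes the value $x_e/y_e$. This gives the last relation of Theorem~\ref{thm:presentation}. Finally, the cyclic invariance of $\rC$ shows that
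\[c(x_0,\dots,x_n)-c(x_1,\dots,x_n,x_0)=([h_{(1,0,1,\dots,1)}]-[h_*])\otimes\rC[u_0:\cdots:u_n].\]
The right side is independent of $x$. Summing over the $n+1$ rotations of $x$ shows that it is zero.

So $\Cor(x)\mapsto c(x)$ defines a linear map $\cG_n(F)\to Q_n$. It is surjective by \eqref{eq:difference}, because Steinberg correlators span $\St^\infty(V)$.

It remains to compute the class of $\bI(y;a_1,\dots,a_n;x)$. The vertices of its simplex $M$ are the points $q_0,\dots,q_n$, where $q_k$ has $t_1=\dots=t_k=y$ and $t_{k+1}=\dots=t_n=x$. Up to sign, $s_{q_k}$ is $[v_1,\dots,v_n]$ tensored with the apartment formed by the linear parts of the facets through $q_k$. For $0<k<n$, these linear parts are
\[v_1,\ v_1-v_2,\dots,\ v_{k-1}-v_k\qquad\text{and}\qquad v_{k+1}-v_{k+2},\dots,\ v_{n-1}-v_n,\ v_n.\]
So $s_{q_k}$ is decomposable. For $k=0$ they are $v_1-v_2,\dots,v_{n-1}-v_n,v_n$. So the class of $s_{q_0}$ is $\epsilon_n\rC[0:v_1:\cdots:v_n]$, where the sign $\epsilon_n$ depends only on $n$. Since $\sum_ks_{q_k}=0$, the class of the pair is
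\[\epsilon_n([q_0]-[q_n])\otimes\rC[0:v_1:\cdots:v_n].\]
Now $q_0(v_i)=a_i-x$ and $q_n(v_i)=a_i-y$. By \eqref{eq:difference}, this class equals $\epsilon_n\bigl(c(x,a_1,\dots,a_n)-c(y,a_1,\dots,a_n)\bigr)$. The required map is $\Cor(x)\mapsto\epsilon_nc(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
By Theorem~\ref{thm:polytopes} and Lemma~\ref{lem:Ispan}, the pairs $\bI$ generate the algebra $\mathsf P$. The map \eqref{eq:PtoA} is surjective.
\end{proof}

\section{Mixed Tate motives over number fields}\label{sec:number}

In this section, $F$ is a number field. The category of mixed Tate motives over $F$ is the category of finite-dimensional graded comodules over a connected graded commutative Hopf algebra $\cH(F)$. The elements of $\cH_n(F)$ are classes of motives framed by a vector in $\mathrm{gr}^W_{2n}$ and a covector on $\mathrm{gr}^W_0$. For $n\ge1$, we have \cite{Le,DG}
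\begin{equation}\label{eq:ext}
\Ext^1(\Q(0),\Q(n))=K_{2n-1}(F)\otimes\Q,\qquad\Ext^i(\Q(0),\Q(n))=0\quad(i\ne1).
\end{equation}
Let $I^{\mathfrak m}(y;a_1,\dots,a_n;x)\in\cH_n(F)$ be the motivic iterated integral. For distinct entries it is, up to sign, a multiple polylogarithm $\mathrm{Li}_{1,\dots,1}$. We use the following theorem.

\begin{theorem}[{Kupers--Rudenko--Sierra \cite[Theorem A]{KRS2}}]\label{thm:KRS}
For $n\ge1$, there is an isomorphism from $\cG_n(F)$ to the indecomposables of $\cH_n(F)$ that sends multiple polylogarithms to motivic multiple polylogarithms. In particular, it sends $I^\cG(y;a_1,\dots,a_n;x)$, with distinct entries, to the class of $\pm I^{\mathfrak m}(y;a_1,\dots,a_n;x)$.
\end{theorem}

\subsection{The motive of a pair of simplices}\label{sec:realization}

We recall the construction of $r$; see \cite{BGSV1,BGSV2} for its Hodge version, and \cite{Go2,Du}. Let $\omega,\mu\in\St(E)$ have disjoint supports. Choose a finite hyperplane arrangement in $\PP^n$ whose flats include both supports. Blow up all flats in order of increasing dimension. This gives a variety $X$ with a normal crossing divisor that has one component for each flat.

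Split this divisor as $D_\cL\cup D_\cM$, so that the components in $\supp(\omega)$ belong to $D_\cL$ and those in $\supp(\mu)$ belong to $D_\cM$. Then
\[\rH^n(X\smallsetminus D_\cL,\ D_\cM\smallsetminus D_\cL)\]
is a mixed Tate motive. It is framed by the logarithmic form $\omega$ and the cycle $\mu$. Enlarging the arrangement, or moving another component from one side to the other, changes this motive by morphisms that respect the frames. So its class in $\cH_n(F)$ is independent of the choices, and it is linear in $\omega$ and $\mu$ whenever a common splitting exists.

On apartment classes, this defines $r\colon A_n(F)\to\cH_n(F)$. The same recipe computes $r([L]\otimes\mu)$ for any $\mu$ with support disjoint from that of $[L]$. To see this, expand $\mu$ by \eqref{eq:straighten} along a general flag and use Lemma~\ref{lem:general}. On generic pairs, $r$ carries the Cartesian product and the coproduct \eqref{eq:coproduct} to the product and coproduct of framed objects \cite{BGSV2,Go2}.

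\begin{lemma}\label{lem:products}
The map $r$ sends a Cartesian product of pairs $\bI(y;a_1,\dots,a_m;x)$ to the product of the corresponding elements $I^{\mathfrak m}(y;a_1,\dots,a_m;x)$, up to sign.
\end{lemma}

\begin{proof}
The product has the form $[1,v_1,\dots,v_n]\otimes\mu$, where $\mu$ is a product of simplices. Take the arrangement consisting of the hyperplane at infinity, the hyperplanes $v_i=0$, and the facets of $\mu$. No vertex of $\mu$ lies on a hyperplane $v_i=0$ or at infinity, so no face does. We may therefore put in $D_\cL$ exactly the flats contained in one of these $n+1$ hyperplanes.

Then $X\smallsetminus D_\cL$ maps properly onto the torus $\{v_1\cdots v_n\ne0\}$, and this map is an isomorphism away from the facets. So the motive is the $n$th cohomology of the torus relative to the facets. By the K\"unneth formula, its framed class is, up to sign, the product of the classes of the factors.

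For a single factor, restrict to the open subset $(\mathbb A^1\smallsetminus\{a_1,\dots,a_m\})^m$. This is a morphism of framed motives. Its target is the relative cohomology group that defines the motivic iterated integral \cite[\S3]{DG}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:Ispan}, we can choose for each $m\ge1$ a set of tuples $(y;a_1,\dots,a_m;x)$ with distinct entries whose elements $I^\cG$ form a basis of $\cG_m(F)$. By Theorem~\ref{thm:polytopes}, the corresponding pairs $\bI$ generate the commutative algebra $\mathsf P$. Since \eqref{eq:PtoA} is surjective, the monomials of degree $n$ in these pairs span $A_n(F)$.

By Theorem~\ref{thm:KRS}, the corresponding elements $I^{\mathfrak m}$ give a basis of the indecomposables of $\cH(F)$. A connected graded commutative Hopf algebra over $\Q$ is a polynomial algebra on any homogeneous lift of such a basis. So the monomials of degree $n$ in these elements form a basis of $\cH_n(F)$.

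By Lemma~\ref{lem:products}, $r$ sends each monomial in the pairs $\bI$ to the corresponding monomial in the elements $I^{\mathfrak m}$, up to sign. It thus carries a spanning family to a basis, and so it is an isomorphism.

Transport the Hopf algebra structure of $\cH(F)$ along $r$. On generic pairs it is given by the operations in Conjecture~\ref{conj}, and these determine it by Theorem~\ref{thm:generic}. The complex \eqref{eq:cobar} becomes the cobar complex of $\cH(F)$, which computes the groups \eqref{eq:ext}. For a number field these are the groups $\mathrm{gr}^n_\gamma K_{2n-i}(F)\otimes\Q$ \cite{Le}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
By Theorem~\ref{thm:main}, an element with vanishing reduced coproduct lies in $\Ext^1(\Q(0),\Q(n))=K_{2n-1}(F)\otimes\Q$. On this group, the real periods at the complex embeddings form the regulator map. The regulator is injective for $n\ge2$ by Borel's theorem; see \cite{Bo,DG}.
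\end{proof}

The proof shows that, for a number field, the surjections in Theorem~\ref{thm:polytopes} and in \eqref{eq:PtoA} are isomorphisms.

\begin{question}
Are they isomorphisms for every infinite field? If so, and if they are compatible with the coproducts, then Conjecture~\ref{conj} is equivalent to \cite[Conjecture A.b]{KRS1}.
\end{question}

\end{document}
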